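\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\cF{\mathscr F}
\def\cM{\mathscr M}
\def\cO{\mathscr O}
\def\cS{\mathscr S}
\def\hX{{\widehat X}}
\def\hY{{\widehat Y}}
\def\hF{{\widehat F}}
\def\wK{{\widetilde K}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{theA}{Theorem}
\renewcommand{\thetheA}{\Alph{theA}}
\newtheorem{corA}[theA]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}

\begin{document}

\title[Vanishing Euler characteristic and solvability by radicals]{Vanishing holomorphic Euler characteristic\\ and solvability by radicals}
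\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Varieties of general type and maximal Albanese dimension with $\chi(\omega)=0$ are fibered by primitive ones. We prove that every primitive variety is solvable by radicals over its Albanese variety, and that the number of nested radicals is bounded in terms of the dimension. The bound is optimal up to a logarithmic factor as a function of the number of simple factors of the Albanese variety, and every finite solvable group is involved in some example. We also show that projective rational cohomology tori, with arbitrary normal singularities, are exactly the finite covers of abelian varieties with geometric genus $1$. They are towers of abelian covers and have the rational Chow groups of an abelian variety.
\end{abstract}

\maketitle

\section*{Introduction}

A smooth complex projective variety $X$ of maximal Albanese dimension satisfies $\chi(X,\omega_X)\ge0$, by a theorem of Green and Lazarsfeld (\cite{GL}). It is a basic problem in the theory of irregular varieties to understand when equality holds.

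Koll\'ar conjectured that it never does when $X$ is of general type (\cite[18.12.1]{Ko}). Ein and Lazarsfeld found a counterexample, a $(\Z/2\Z)^2$-cover of a product of three elliptic curves (\cite[Example 1.13]{EL}). Up to \'etale covers, their construction gives all examples in dimension $3$ (\cite{CDJ}) and, more generally, all examples whose Albanese variety has three simple factors (\cite{CJ}).

In general, the problem reduces to \emph{primitive} varieties: those of general type, of maximal Albanese dimension, and with $\chi=0$, in which no proper subvariety through a very general point has $\chi=0$. Their Albanese morphisms are surjective and generically finite, and so have a monodromy group. Debarre, Jiang, and Lahoz constructed primitive $(\Z/p\Z)^2$-covers for every prime $p$, which disproved the description of primitive varieties conjectured in \cite{CJ}. They also proved that a primitive variety whose Albanese morphism factors through no smaller variety of general type is, birationally and up to an \'etale cover, a finite quotient of a product (\cite[Theorem 3.4]{DJL}). That theorem does not identify the finite groups involved.

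Our main result applies to all primitive varieties, in all dimensions.

\begin{theA}\label{A}
Let $X$ be a primitive variety, let $G$ be the monodromy group of its Albanese morphism $a_X\colon X\to A_X$, and let $m$ be the number of simple factors of $A_X$.
\begin{itemize}
\item[1)] The group $G$ is solvable, of derived length at most $m(3+\log_2m)$.
\item[2)] If the extension $\C(X)/\C(A_X)$ is Galois, $G$ is nilpotent.
\end{itemize}
\end{theA}

Since $m\le\dim(X)$, every rational function on $X$ is obtained from abelian functions by extracting roots, nested to a depth which depends only on the dimension. The failure of Koll\'ar's conjecture for varieties of maximal Albanese dimension is thus entirely due to solvable covers.

\begin{corA}\label{B}
Let $X$ be a smooth projective variety of general type and of maximal Albanese dimension.
\begin{itemize}
\item[1)] We have $\chi(X,\omega_X)=0$ if, and only if, $X$ has a fibration, possibly onto a point, whose general fiber has $\chi=0$ and is birational to a cover of an abelian variety with solvable monodromy.
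\item[2)] If $a_X$ is surjective and its monodromy group has no non-trivial abelian normal subgroup, then $\chi(X,\omega_X)>0$.
\end{itemize}
\end{corA}

When $a_X$ is surjective, there is a canonical choice for this fibration (Corollary \ref{canonical}).

The motivation of \cite{DJL} was Catanese's question (\cite{Cat}) on \emph{rational cohomology tori}, the normal compact K\"ahler spaces whose rational cohomology ring is the exterior algebra on $H^1$. These spaces have since been used in counterexamples concerning zeros of one-forms (\cite{SW,CKSW}). Their study reduces to the projective case (\cite[Theorem A]{DJL}), and the projective ones with rational singularities have geometric genus $1$. We show that the assumption on the singularities is unnecessary and that this single condition is also sufficient.

\begin{theA}\label{C}
A normal projective variety $X$ is a rational cohomology torus if, and only if, there is a finite surjective morphism $f\colon X\to A$ to an abelian variety and the desingularizations of $X$ have geometric genus $1$. In that case,
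\begin{itemize}
\item[1)] the map $f_*\colon\CH_\bullet(X)_\Q\to\CH_\bullet(A)_\Q$ is an isomorphism;
\item[2)] if $A$ has $m$ simple factors, $f$ is a composition of at most $m$ abelian Galois covers between rational cohomology tori.
\end{itemize}
\end{theA}

Finally, the solvability in Theorem \ref{A} cannot be replaced by any stronger condition which passes to subquotients.

\begin{theA}\label{D}
Every finite solvable group is a subquotient of the Albanese monodromy group of a primitive variety which is birational to a rational cohomology torus. For each $r\ge1$, there is such a variety with $m=2r+1$ whose monodromy group has derived length at least $r$.
\end{theA}

These results give a criterion for $\chi=0$ and determine which kinds of groups occur. They do not give a list of families.

In Section \ref{s1}, we express the condition $\chi=0$ in terms of the monodromy: each irreducible constituent of the permutation representation must have a branch divisor which is invariant by some non-zero abelian subvariety. This is the finite monodromy case of a known principle (see \cite{W,S} for perverse sheaves and \cite{PPS} for Hodge modules), and we deduce it from the decomposition theorem of Chen and Jiang. Theorem \ref{C} is proved in Section \ref{s2}.

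Section \ref{s3} contains the proof of Theorem \ref{A}. The point is that the permutation representation is an algebra. Multiplying functions produces new constituents, whose branch divisors are again invariant, and this forces many commutators to vanish (Lemma \ref{key}). For Galois covers, the underlying group-theoretic problem is close to the existence of faithful irreducible representations, studied by Gasch\"utz (\cite{Ga}) and by Caprace and de la Harpe (\cite{CdH}).

The examples in Section \ref{s4} are obtained by iterating the construction of \cite[Examples 4.1 and 4.3]{DJL}. The use of torsion twists to reach $p_g=1$ goes back to Chen and Hacon (\cite{CH}).

\subsection*{Notation}
Varieties are complex, irreducible, and projective. We write $\chi(X)$ and $p_g(X)$ for $\chi(X',\omega_{X'})$ and $h^0(X',\omega_{X'})$, where $X'$ is any desingularization of $X$. A \emph{cover} is a finite surjective morphism from a normal variety. The letter $K$, with or without decorations, denotes an abelian variety, usually a subvariety of $A$. Simple factors are counted with multiplicities. Representations are complex, and a \emph{constituent} is an irreducible summand. We often use the fact that a normal subgroup which acts non-trivially on an irreducible representation has no non-zero invariants in it. Statements of \cite{DJL} are numbered as in the arXiv version.

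\section{Monodromy and the Euler characteristic}\label{s1}

Let $f\colon X\to A$ be a cover of an abelian variety. Let $\hX\to A$ be its Galois closure, with group $G$, and write $X=\hX/H$. The monodromy group $G$ acts faithfully on $\Omega:=G/H$. We denote by $\C[\Omega]$ the algebra of functions on $\Omega$, and we call its constituents the \emph{constituents of $X$}.

For an abelian subvariety $K\subset A$, let $N_K\subset G$ be the normal subgroup generated by the inertia groups of the prime divisors of $\hX$ whose image $D\subset A$ satisfies $D+K\ne D$. We have
\begin{equation}\label{sum}
N_0=1\qquad\text{and}\qquad N_{K+K'}=N_KN_{K'}.
\end{equation}
By purity of the branch locus, $\hX/N_A\to A$ is \'etale, hence $G/N_A$ is abelian.

\begin{defi}
Let $V$ be an irreducible representation of $G$. We denote by $K(V)$ the largest abelian subvariety $K$ of $A$ such that $N_K$ acts trivially on $V$. We say that $V$ is \emph{$K$-full} if $K(V)\cap K$ is finite.
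\end{defi}

The variety $K(V)$ exists by \eqref{sum}. It is the connected stabilizer of the branch divisor of $\hX/\Ker(V)\to A$, so it does not change if we replace $\hX$ by a larger Galois cover. The representation $V$ is $K$-full exactly when $N_{K'}$ acts non-trivially on it for every non-zero $K'\subset K$.

\begin{lemm}\label{lift}
Let $Y\to A$ be a Galois cover with group $\Gamma$, whose branch divisor is invariant by $K$. The monodromy along the cosets of $K$ maps $\pi_1(K)$ to the center of $\Gamma$. Let $\wK\to K$ be the isogeny defined by the kernel of this homomorphism. Then $\wK$ acts on $Y$, lifting the translations and commuting with $\Gamma$, and $\Ker(\wK\to K)$ acts as the image of $\pi_1(K)$ in $\Gamma$.

If $K\ne0$, every intermediate cover has $\chi=0$ and is not of general type.
\end{lemm}

\begin{proof}
Let $U\subset A$ be the complement of the branch divisor. The action of the simply connected group $\Lie(K)$ on $U$ lifts uniquely to the covering space $Y_U$, and it commutes with $\Gamma$ by uniqueness. The lattice $\pi_1(K)$ acts by deck transformations, which are therefore central. We obtain an action of $\wK$ on $Y_U$. It extends to $Y$ because $Y$ is normal and finite over $A$, and it is algebraic because $\wK\times Y$ is projective.

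This action descends to any intermediate cover and lifts to a functorial desingularization $Y'$ of that cover. Choose a quotient $A\to B$ which restricts to an isogeny on $K$, and let $Y'_0$ be the fiber of $Y'\to B$ over $0$. The action map $\wK\times Y'_0\to Y'$ is finite, \'etale, and surjective. This proves the last assertion.
\end{proof}

Applying the lemma to $\hX/\Ker(V)$, we see that $\pi_1(K(V))$ acts on $V$ through a character
\[c_V\colon\pi_1(K(V))\longrightarrow\C^*.\]

Next, fix $K\subset A$ and let $\hX\to\hY\to A/K$ be the Stein factorization. Let $M_K\subset G$ be the kernel of the action on $\hY$. A general fiber $\hF$ of $\hX\to\hY$ is a Galois cover of a coset $a+K$, with group $M_K$.

\begin{lemm}\label{fiber}
For every $K'\subset K$, the group $N_{K'}$ is the same for the two covers $\hX\to A$ and $\hF\to a+K$. If $V$ is an irreducible representation of $G$ and $W$ is a constituent of $V|_{M_K}$, then $K(W)$ is the neutral component of $K(V)\cap K$.
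\end{lemm}

\begin{proof}
Let $D$ be a component of the branch divisor. If $D$ is invariant by $K$, it does not meet $a+K$. Otherwise it dominates $A/K$. Each prime divisor $\widehat D$ above $D$ then dominates $\hY$, so it meets $\hF$ in a non-empty divisor. Since $a$ is general, the components of that divisor have the same inertia group as $\widehat D$.

If $D$ is invariant by $K'$, so are all the components of $D\cap(a+K)$. If it is not, the set $\{x\in D\mid x+K'\subset D\}$ is a proper closed subset of $D$, hence none of these components is invariant. This proves the first assertion. The second follows, because the normal subgroup $N_{K'}$ of $G$ acts trivially on $W$ if, and only if, it acts trivially on $V$.
\end{proof}

Let $Z\to\hX$ be a $G$-equivariant desingularization and let $g\colon Z\to A$ be the induced morphism. For each irreducible representation $V$, set
\[\cS_V:=(g_*\omega_Z\otimes V)^G.\]
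This is a torsion-free direct summand of $g_*\omega_Z$, of rank $\dim(V)$. Invariant regular forms of top degree descend to regular forms on desingularizations of quotients. Hence $\cS_V$ can be computed from any Galois cover through whose group $V$ factors, and $(g_*\omega_Z)^H$ is the direct image of the canonical sheaf of a desingularization of $X$. If $m_V$ is the multiplicity of $V$ in $\C[\Omega]$, Grauert--Riemenschneider vanishing gives
\begin{equation}\label{chi}
\chi(X)=\sum_Vm_V\,\chi(A,\cS_V),\qquad p_g(X)=\sum_Vm_V\,h^0(A,\cS_V).
\end{equation}

We use the following results.
\begin{itemize}
\item For $P\in\mathrm{Pic}^0(A)$ general, $g_*\omega_Z\otimes P$ has no higher cohomology (\cite{GL}). Every direct summand $\cS$ of $g_*\omega_Z$ therefore satisfies $h^0(A,\cS)\ge\chi(A,\cS)\ge0$.
\item We have $g_*\omega_Z\simeq\bigoplus_ip_i^*\cF_i\otimes P_i$, where the $p_i\colon A\to A_i$ are quotients with connected fibers, the $\cF_i$ are M-regular sheaves, and the $P_i$ are torsion line bundles (the decomposition theorem of \cite{CJ}).
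\item A non-zero M-regular sheaf has positive Euler characteristic (\cite{PP}), and direct summands of M-regular sheaves are M-regular.
\end{itemize}

\begin{prop}\label{crit}
Let $V$ be an irreducible representation of $G$.
\begin{itemize}
\item[1)] We have $\chi(A,\cS_V)>0$ if, and only if, $K(V)=0$.
\item[2)] If the character $c_V$ is trivial, then $h^0(A,\cS_V)>0$.
\end{itemize}
\end{prop}

\begin{proof}
If $K(V)\ne0$, we have $\chi(\hX/\Ker(V))=0$ by Lemma \ref{lift}, hence $\chi(A,\cS_V)=0$ by \eqref{chi}.

Assume conversely $\chi(A,\cS_V)=0$, and let $\cS$ be an indecomposable summand of $\cS_V$. By the Krull--Schmidt theorem, $\cS$ is a summand of some $p_i^*\cF_i\otimes P_i$. Since $\chi(A,\cS)=0$, the variety $K:=\Ker(p_i)$ has dimension $k>0$. The restriction of $\cS$ to a general coset $a+K$ is a non-zero sum of copies of $P_i$. Thus
\[H^k(a+K,\cS_V\otimes P_i^{-1})\ne0.\]
By generic base change and Serre duality on $g^{-1}(a+K)$, this means that $V$ occurs in $\bigoplus_{\hF}H^0(\hF,P_i)$, where $\hF$ runs through the components of the inverse image of $a+K$ in $\hX$. Each non-zero summand is spanned by a nowhere vanishing section, so an element of $M_K$ with a fixed point on $\hF$ acts trivially on it. By Lemma \ref{fiber}, such elements generate $N_K$. Hence $N_K$ acts trivially on $V$ and $K(V)\ne0$. This proves 1).

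For 2), set $K:=K(V)$ and let $U$ be the complement of the branch divisor of $\hX/\Ker(V)$. The sequence $\pi_1(K)\to\pi_1(U)\to\pi_1(U/K)\to1$ is exact. If $c_V$ is trivial, $\hX/\Ker(V)$ is therefore the pullback of a Galois cover of $A/K$. The sheaf $\cS_V$ is the pullback of the corresponding sheaf on $A/K$. By 1), that sheaf has positive Euler characteristic, hence a non-zero section.
\end{proof}

\begin{coro}\label{full}
Let $K\subset A$ and let $F$ be a component of a general fiber of $X\to A/K$. Then $\chi(F)>0$ if, and only if, $X$ has a $K$-full constituent. In particular, $\chi(X)=0$ if, and only if, $K(V)\ne0$ for every constituent $V$ of $X$.
\end{coro}

\begin{proof}
The components of the fiber correspond to the orbits of $M_K$ on $\Omega$, which are permuted transitively by $G$. Hence every constituent of $F$ occurs in the restriction of a constituent of $X$, and the restriction of every constituent of $X$ contains a constituent of $F$. We conclude with Lemma \ref{fiber}, Proposition \ref{crit}, and \eqref{chi}.
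\end{proof}

\section{A characterization of rational cohomology tori}\label{s2}

We keep the notation of Section \ref{s1} and assume $A\ne0$.

\begin{theo}\label{tori}
For a cover $f\colon X\to A$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $f^*\colon H^\bullet(A,\Q)\to H^\bullet(X,\Q)$ is an isomorphism;
\item[(ii)] $p_g(X)=1$;
\item[(iii)] the character $c_V$ is non-trivial for every non-trivial constituent $V$ of $X$.
\end{itemize}
They imply that $f_*\colon\CH_\bullet(X)_\Q\to\CH_\bullet(A)_\Q$ is an isomorphism.
\end{theo}

\begin{proof}
Assume (i) and set $n:=\dim(X)$. Let $X'\to X$ be a desingularization which is an isomorphism outside a proper closed subset $S\subset X$, and let $E\subset X'$ be the inverse image of $S$. There is an exact sequence of mixed Hodge structures
\[H^n(X)\longrightarrow H^n(X')\oplus H^n(S)\longrightarrow H^n(E).\]
Since $\dim(E)<n$, we have $F^nH^n(E)=0$ (\cite[8.2.4]{De}). By strictness, $F^nH^n(X)$ surjects onto $F^nH^n(X')=H^0(X',\omega_{X'})$. By (i), $F^nH^n(X)\simeq F^nH^n(A)$ has dimension $1$, so (ii) holds.

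The trivial representation contributes $h^0(A,\cO_A)=1$ to $p_g(X)$ in \eqref{chi}. Hence (ii) implies (iii) by Proposition \ref{crit}.2).

Assume (iii). Let $T(-)$ denote either cohomology or Chow groups, with complex coefficients. In both cases, $T$ of a quotient by a finite group is the subspace of invariants (see \cite[Example 1.7.6]{F} for Chow groups). We must prove $T(\hX)^H=T(\hX)^G$. It suffices to show that no non-trivial constituent $V$ of $X$ occurs in $T(\hX)$.

If $V$ occurs in $T(\hX)$, it occurs in $T(Y)$, where $Y:=\hX/\Ker(V)$. By (iii) and Lemma \ref{lift}, there are an action $\mu\colon\wK\times Y\to Y$ and a torsion point $z\in\wK$ which acts on $Y$ as a deck transformation and on $V$ as a scalar different from $1$. But $z$ acts trivially on cohomology, because $\wK$ is connected. For a cycle $\alpha$ on $Y$, we have
\[z_*\alpha-\alpha=\mu_*\bigl(([z]-[0])\times\alpha\bigr).\]
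Zero-cycles of degree $0$ form a nilpotent ideal of $\CH_0(\wK)_\Q$ for the Pontryagin product (\cite{Bl}). The class $[z]$ is therefore unipotent and of finite order, hence equal to $[0]$. Thus $z$ also acts trivially on $\CH_\bullet(Y)_\Q$. It follows that $V$ does not occur in $T(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \cite[Proposition 1.4]{DJL}, a normal projective variety is a rational cohomology torus exactly when it is a cover of an abelian variety satisfying (i). It only remains to prove 2), which we do by induction on $m$, the case $m=0$ being trivial.

By (iii), we have $K(V)\ne0$ for all constituents $V$. Every function on $\Omega$ is thus a sum of functions each of which is invariant by some $N_K$ with $K\ne0$. Since functions separate points, we obtain $H=\bigcap_{K\ne0}HN_K$. In other words, $\C(X)$ is the compositum of the fields $\C(\hX/HN_K)$.

Fix $K\ne0$ and let $X\to X_K\to A/K$ be the Stein factorization. We have $\hX/HM_K=X_K\times_{A/K}A$. This variety is dominated by $X$, so $p_g(X_K)=1$. By induction, $\hX/HM_K\to A$ is a composition of at most $m-1$ abelian Galois covers.

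By Lemma \ref{fiber}, the cover $\hF/N_K\to a+K$ is \'etale. Its group $M_K/N_K$ is therefore the image of $\pi_1(K)$, which is central in $G/N_K$ by Lemma \ref{lift}. Hence $\hX/HN_K\to\hX/HM_K$ is an abelian Galois cover.

A compositum of towers of $m$ abelian extensions is again such a tower. All intermediate covers of $X\to A$ have $p_g=1$, so they are rational cohomology tori.
\end{proof}

\begin{rema}\label{ueno}
A smooth variety of maximal Albanese dimension with $p_g=1$ has a surjective Albanese morphism (\cite{U}). Taking the Stein factorization of this morphism therefore gives a bijection between birational classes of such varieties and isomorphism classes of projective rational cohomology tori.

Since (iii) implies $\chi=0$, Theorems C and D of \cite{DJL}, which are deduced there from the vanishing of $\chi$, hold without any assumption on the singularities.
\end{rema}

\section{The monodromy of primitive varieties}\label{s3}

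We recall two facts (\cite{CDJ,CJ}, see \cite[Lemmas 3.1 and 3.3]{DJL}). A smooth variety of general type and maximal Albanese dimension with $\chi=0$ has a fibration, possibly onto a point, whose general fiber is primitive. The Albanese morphism of a primitive variety is surjective.

By Corollary \ref{full}, the Stein factorization of the Albanese morphism of a primitive variety is a cover $X\to A$ with the following property:
\begin{equation}\tag{P}\label{P}
\begin{gathered}
K(V)\ne0\text{ for every constituent $V$ of $X$, and}\\
\text{$X$ has a $K$-full constituent for every $K\ne A$.}
\end{gathered}
\end{equation}

\begin{rema}\label{conv}
Conversely, a ramified cover which satisfies \eqref{P} is birational to a primitive variety. It has $\chi=0$, and the components of the general fibers of $X\to A/K$ have $\chi>0$ for all $K\ne A$. It is of general type: otherwise, by \cite{Ka}, these components would be \'etale covers of cosets of $K$ for some $K\ne0$.

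Suppose that a proper subvariety through a very general point has $\chi=0$. It is of general type and of maximal Albanese dimension, so it is covered by primitive varieties. These map onto cosets of some $K\ne A$. As there are only countably many $K$, they are components of general fibers of $X\to A/K$, which is a contradiction.
\end{rema}

\subsection{A lemma on induced representations}

\begin{lemm}\label{key}
Let $H_1\subset H_2$ be finite groups, set $\Phi:=H_2/H_1$, and let $\rho$ be an irreducible representation of $H_1$. Assume that the kernel of each constituent of $\Ind_{H_1}^{H_2}\rho$ acts transitively on $\Phi$. Then each of these kernels acts on $\Phi$ through a nilpotent group of class at most $2$.
\end{lemm}

\begin{proof}
Let $T_0$ be a constituent, with kernel $Q_0$. Since $H_2=H_1Q_0$, the restriction of $T_0$ to $H_1$ is irreducible, hence isomorphic to $\rho$ by Frobenius reciprocity. The projection formula gives
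\[\Ind_{H_1}^{H_2}\rho\simeq T_0\otimes\C[\Phi].\]
Let $E$ be a constituent of $\C[\Phi]$ and let $B_0$ be the image of $Q_0$ in $\GL(E)$. It suffices to prove that $B_0$ has class at most $2$. Fix a non-zero vector $e\in E$ invariant by $H_1$.

Let $T$ be a constituent of $T_0\otimes E$, let $Q$ be its kernel, and let $B$ be the image of $Q$ in $\GL(E)$. Since $E\subset T_0^\vee\otimes T$, the group $Q_0\cap Q$ acts trivially on $E$. This group contains $[Q_0,Q]$, so $B_0$ and $B$ commute. As $Q_0$ and $Q$ are transitive on $\Phi$, we have
\[B_0e=Be=H_2e,\]
and this set spans $E$. An endomorphism of $E$ which commutes with $B_0$, or with $B$, is therefore determined by its value at $e$. This has two consequences.
\begin{itemize}
\item The relation $b_0e=be$ defines an anti-isomorphism between $B_0$ and $B$.
\item The group $B$ consists of all endomorphisms which commute with $B_0$ and send $e$ into $H_2e$. In particular, it does not depend on $T$.
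\end{itemize}

Let now $T'$ be any constituent of $T_0\otimes E$, with kernel $Q'$. We have $T_0\subset T\otimes E^\vee$, hence $T'\subset T\otimes E^\vee\otimes E$. Thus $Q$ acts on $T'$ through its quotient $B$. The subgroup $[Q,Q']$ of $Q\cap Q'$ acts trivially on $T'$, and it maps onto $[B,B]$ because $Q$ and $Q'$ both have image $B$. Therefore $[Q,Q]$ acts trivially on $T'$.

This holds for all $T'$, so $[Q,Q]$ acts trivially on $T_0\otimes E$. A tensor product of two linear maps is the identity only if both are scalars. Hence $[B,B]$ consists of scalars, and $B$ and $B_0$ have class at most $2$.
\end{proof}

\subsection{Solvability}
The following theorem implies Theorem \ref{A}.1).

\begin{theo}\label{solv}
Let $X\to A$ be a cover which satisfies \eqref{P}, and let $m$ be the number of simple factors of $A$. There are normal subgroups
\[1=R_1\subset R_2\subset\dots\subset R_m=N_A\]
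of $G$ such that the commutator subgroup of $R_{j+1}/R_j$ is nilpotent of class at most $2(m-j)$. In particular, $G$ is solvable, of derived length at most $m(3+\log_2m)$.
\end{theo}

\begin{proof}
For $1\le j\le m$, let $R_j$ be the group of elements of $N_A$ which act trivially on $G/HN_K$ for every $K\subset A$ with $j$ simple factors. These subgroups are normal in $G$ and form an increasing sequence, with $R_m=N_A$. By \eqref{P}, each constituent of $X$ is contained in $\C[\Omega]^{N_K}=\C[G/HN_K]$ for some simple $K$. Hence $R_1$ acts trivially on $\C[\Omega]$, and $R_1=1$.

Fix $j<m$ and $K\subset A$ with $j$ simple factors. Set
\[R:=R_{j+1},\qquad H_1:=HN_K,\qquad H_2:=H_1R,\qquad\Phi:=H_2/H_1\subset G/H_1.\]
We study the action of $R$ on $\Phi$ in four steps.

\medskip\noindent{\bf Step 1.} \emph{If $K'\not\subset K$, the group $N_{K'}\cap H_2$ is transitive on $\Phi$.}

The variety $K+K'$ has at least $j+1$ simple factors, so $R\subset HN_{K+K'}=H_1N_{K'}$. Thus $H_1\subset H_2\subset H_1N_{K'}$, which gives $H_2=H_1(N_{K'}\cap H_2)$.

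\medskip\noindent{\bf Step 2.} \emph{The sum $\cM\subset\C[\Omega]$ of the $K$-full isotypic components is induced from $H_1$.}

Let $v$ be a function on $G/H_1$, viewed as an $N_K$-invariant function on $\Omega$. Multiplication by $v$ is an $N_K$-equivariant endomorphism of $\C[\Omega]$. If a constituent $V$ is not $K$-full, there is a non-zero $K'\subset K$ such that $N_{K'}$ acts trivially on $V$. This group has no non-zero invariants in $\cM$, so $v\cM$ projects to zero in the $V$-isotypic component. Hence $v\cM\subset\cM$.

We apply this to the characteristic functions of the points of $G/H_1$. We obtain $\cM=\Ind_{H_1}^G\cM_0$, where $\cM_0$ is the space of functions in $\cM$ supported on $H_1/H$. Likewise, the functions in $\cM$ supported on $H_2/H$ form the representation $\cM_1=\Ind_{H_1}^{H_2}\cM_0$ of $H_2$.

\medskip\noindent{\bf Step 3.} \emph{If $W$ is a $K$-full constituent of $X$, the group $N_{K(W)}\cap H_2$ acts on $\Phi$ through a nilpotent group of class at most $2$.}

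Each constituent $T$ of the representation $\cM_1$ of $H_2$ occurs in the restriction of a $K$-full constituent $V$ of $X$. By \eqref{P}, the variety $K(V)$ is non-zero, so it is not contained in $K$. The kernel of $T$ contains $N_{K(V)}\cap H_2$, which is transitive on $\Phi$ by Step 1. Thus Lemma \ref{key} applies to every constituent $\rho$ of $\cM_0$, and the kernel of every such $T$ acts on $\Phi$ through a group of class at most $2$.

Restriction of functions to $H_2/H$ is an $H_2$-equivariant map $\cM\to\cM_1$. It is non-zero on any copy of $W$, since $G$ is transitive on $\Omega$. Hence one of the representations $T$ occurs in $W|_{H_2}$, and its kernel contains $N_{K(W)}\cap H_2$.

\medskip\noindent{\bf Step 4.} \emph{The group $[R,R]$ acts on $\Phi$ through a nilpotent group of class at most $2(m-j)$.}

Let $K^+$ be the sum of $K$ and of the varieties $K(W)$, for all $K$-full constituents $W$. If $K^+\ne A$, there is by \eqref{P} a $K^+$-full constituent $W$. It is also $K$-full, so $0\ne K(W)\subset K^+$, which is absurd. Thus $K^+=A$, and there are $K$-full constituents $W_1,\dots,W_s$, with $s\le m-j$, such that
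\[A=K+K(W_1)+\dots+K(W_s).\]
By \eqref{sum}, and since all these groups are normal,
\[[R,R]\subset[N_A,R]=[N_K,R]\cdot\prod_{i=1}^s[N_{K(W_i)},R].\]
The first factor is contained in $N_K$ and acts trivially on $\Phi$. The other factors are normal subgroups of $H_2$ contained in the groups $N_{K(W_i)}\cap H_2$, so they act through groups of class at most $2$ by Step 3. By Fitting's theorem, a product of $s$ normal subgroups of class at most $2$ has class at most $2s$. This proves Step 4.

\medskip
The term of index $2(m-j)+1$ of the lower central series of $[R,R]$ is normal in $G$ and fixes a point of $G/H_1$, so it acts trivially on $G/H_1=G/HN_K$. This holds for all $K$ with $j$ simple factors. That term is therefore contained in $R_j$, which is the first assertion.

A nilpotent group of class $c\ge1$ has derived length at most $1+\log_2c$, and $G/N_A$ is abelian. The derived length of $G$ is thus at most
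\[1+\sum_{j=1}^{m-1}\bigl(3+\log_2(m-j)\bigr)\le m(3+\log_2m).\qedhere\]
\end{proof}

For an arbitrary cover $X\to A$, there is by \eqref{sum} a largest abelian subvariety $K_{\rm sol}\subset A$ such that $N_{K_{\rm sol}}$ is solvable.

\begin{coro}\label{canonical}
Let $X\to A$ be any cover and let $F$ be a component of a general fiber of $X\to A/K_{\rm sol}$. Then $F$ is a cover of a coset of $K_{\rm sol}$ with solvable monodromy, and $\chi(X)=0$ if, and only if, $\chi(F)=0$.
\end{coro}

\begin{proof}
The group $M_K/N_K$ is abelian for all $K$, by Lemma \ref{fiber}. This gives the first assertion. If $\chi(F)=0$, then $\chi(X)=0$ by Corollary \ref{full}.

Assume $\chi(X)=0$ and choose $K$ minimal such that $X$ has no $K$-full constituent. By Lemma \ref{fiber} and the proof of Corollary \ref{full}, each component of a general fiber of $X\to A/K$ satisfies \eqref{P}. By Theorem \ref{solv}, the group $M_K$ acts on each of its orbits in $\Omega$ through a solvable group. Since it acts faithfully on $\Omega$, it is solvable. Hence $K\subset K_{\rm sol}$, no constituent is $K_{\rm sol}$-full, and $\chi(F)=0$.
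\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
If $\chi(X)=0$, we apply Theorem \ref{A}.1) to the general fiber of a fibration with primitive fibers. Conversely, a variety of maximal Albanese dimension fibered by varieties with $\chi=0$ has $\chi=0$, by a result of Hacon and Pardini (see \cite[Introduction]{CDJ}). This proves 1).

In the situation of 2), the monodromy group has no non-trivial solvable normal subgroup, so $N_{K_{\rm sol}}=1$. Since $X$ is of general type, Lemma \ref{lift} gives $K_{\rm sol}=0$. Hence $\chi(X)>0$ by Corollary \ref{canonical}.
\end{proof}

\subsection{Galois covers}

\begin{proof}[Proof of Theorem \ref{A}.2)]
Here $H=1$, so all irreducible representations of $G$ are constituents. The Albanese morphism factors through no non-trivial isogeny, hence $G=N_A$.

Assume that $G$ is not nilpotent. It then has a non-central chief factor $M_1/M_2$. Let $C$ be maximal among the normal subgroups of $G$ such that $C\cap M_1=M_2$. The image $M$ of $M_1$ in $G/C$ is the only minimal normal subgroup of $G/C$, and it is not central. Choose an irreducible representation $V$ of $G/C$ on which $M$ acts non-trivially.

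Let $K_0$ be the largest abelian subvariety such that $N_{K_0}$ centralizes $M$. Since $K_0\ne A$, there is a $K_0$-full representation $W$. The variety $K(W)$ is non-zero, hence not contained in $K_0$. The group $Q:=N_{K(W)}$ therefore acts trivially on $W$ and satisfies $[M,Q]=M$.

Let $K\ne0$. If $N_K\subset C$, then $K\subset K_0$, so $N_K$ acts trivially on $V$ and has no non-zero invariants in $W$. Otherwise, the image of $N_K$ in $G/C$ contains $M$, and so does the image of $[N_K,Q]$. This subgroup of $N_K\cap Q$ acts trivially on $W$ and has no non-zero invariants in $V$.

In both cases, $N_K$ has no non-zero invariants in $V\otimes W$. Every constituent $U$ of $V\otimes W$ thus satisfies $K(U)=0$, which contradicts \eqref{P}.
\end{proof}

\section{Examples with large monodromy}\label{s4}

Fix prime numbers $p_1,\dots,p_r$, with $r\ge1$. Define transitive permutation groups by $\Gamma_0:=1$ and $\Gamma_{i+1}:=(\Z/p_{i+1}\Z)\wr\Gamma_i$, so that $\Gamma_i$ has degree $p_1\cdots p_i$.

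\begin{exam}[Primitive rational cohomology tori whose monodromy group surjects onto $\Gamma_r$]\label{ex}
For $0\le i\le r$, we construct a product $A_i$ of simple abelian varieties of dimension $>r$, which we call its factors, a cover $X_i\to A_i$, and an intermediate cover $Y_i\to A_i$, with the following properties.
\begin{itemize}
\item[(a)] As $V$ runs through the constituents of $X_i$, the varieties $K(V)$ which are simple generate $A_i$.
\item[(b)] There are subgroups $\Lambda_K\subset\Hom(\pi_1(K),\C^*)$, one for each factor $K$ and each generated by at most $i$ elements, such that for every non-trivial constituent $V$, there is a factor $K\subset K(V)$ with $c_V|_{\pi_1(K)}\in\Lambda_K\smallsetminus\{1\}$.
\item[(c)] Every non-trivial constituent of $X_i$ is ramified.
\item[(d)] The monodromy group of $Y_i\to A_i$ is $\Gamma_i$.
\end{itemize}
We start from a simple abelian variety $X_0=Y_0=A_0$. Assume that $X_i$ and $Y_i$ are constructed, with $i<r$, and set $p:=p_{i+1}$.

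For $0\le j<p$, choose a simple abelian variety $K_j$ of dimension $>r$ and a rational function $h_j$ on $K_j$ which vanishes to order $1$ along some prime divisor. Let $\kappa_j$ be the Kummer character defined by $h_j^{1/p}$. Set
\[A_{i+1}:=A_i\times K_0\times\dots\times K_{p-1}.\]

Choose a character $\eta$ of order $p$ of $\pi_1(A_i)$ whose restriction to each factor $K$ is not in $\Lambda_K$. This is possible because $2\dim(K)>i$. Choose also a character $\eta'$ of order $p$ of $\pi_1(\prod_jK_j)$ which is non-trivial on each $K_j$. These are the Kummer characters of rational functions $e$ on $A_i$ and $e'$ on $\prod_jK_j$.

Finally, let $D'\subset Y_i$ be a general very ample divisor. It maps birationally onto an ample prime divisor $D\subset A_i$, along which $X_i\to A_i$ is unramified. Choose $g\in\C(Y_i)$ with valuation $1$ along $D'$ and $0$ along the other prime divisors above $D$.

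We define $X_{i+1}$ by adjoining to the function field of $X_i\times\prod_jK_j$ two elements $x$ and $y$ with
\[x^p=e\prod_jh_j,\qquad y^p=e'g\prod_jh_j^{\,j}.\]
The valuations along the zeros of the $h_j$ show that this extension has degree $p^2$. We define $Y_{i+1}$ by adjoining $y$ to the function field of $Y_i\times\prod_jK_j$.

For $b\in\Z/p\Z$, let $I_b$ be the representation of the absolute Galois group of $\C(A_i)$ induced from the Kummer character of $g^b$ over $\C(X_i)$. Thus $I_0$ is the permutation representation of $X_i$. Using the basis $(x^ay^b)$, we see that the constituents of $X_{i+1}$ are the representations
\[U=(\eta^a\otimes V)\boxtimes\Bigl(\eta'^{\,b}\otimes\bigl(\kappa_0^{a}\boxtimes\kappa_1^{a+b}\boxtimes\dots\boxtimes\kappa_{p-1}^{a+(p-1)b}\bigr)\Bigr),\]
where $a,b\in\Z/p\Z$ and $V$ is a constituent of $I_b$. Since $K_j$ is simple and the non-trivial powers of $\kappa_j$ are ramified, we have
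\[K(U)=K(V)\times\prod_{a+jb=0}K_j.\]

We check the four properties. For $(a,b)=(1,0)$, we recover all the varieties $K(V)$ attached to $X_i$. Some constituent $V$ of $I_1$ is ramified along the ample divisor $D$, hence satisfies $K(V)=0$. With this $V$ and $(a,b)=(-j,1)$, we get $K(U)=K_j$. This proves (a).

For (b), we add the restriction of $\eta$ to the generators of each old group $\Lambda_K$, and we let $\Lambda_{K_j}$ be generated by the restriction of $\eta'$. If $b\ne0$, there is an index $j$ with $a+jb=0$, and $c_U$ restricts on $K_j$ to $\eta'^{\,b}\ne1$. If $b=0$, take the factor $K$ given by (b) for $V$, or any factor of $A_i$ if $V$ is trivial. On $K$, the character $c_U$ is $\eta^ac_V$. By the choice of $\eta$, it is non-trivial unless $U$ is trivial.

Property (c) holds because, for $(a,b)\ne(0,0)$, some exponent $a+jb$ is non-zero.

The monodromy group of $Y_{i+1}$ is a subgroup of $(\Z/p\Z)\wr\Gamma_i$ which surjects onto $\Gamma_i$. By the choice of $g$, the inertia along $D\times\prod_jK_j$ is generated by a single $p$-cycle, supported on one block. Its conjugates generate the base of the wreath product, which proves (d).
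\end{exam}

\begin{proof}[Proof of Theorem \ref{D}]
By (b) and Theorem \ref{tori}, the variety $X_r$ of Example \ref{ex} is a rational cohomology torus, and $K(V)\ne0$ for all its constituents. If $K\ne A_r$, there is by (a) a constituent $V$ such that $K(V)$ is simple and not contained in $K$. This $V$ is $K$-full. Thus \eqref{P} holds, and $X_r$ is birational to a primitive variety by Remark \ref{conv}.

By Remark \ref{ueno}, the Albanese variety of a desingularization of $X_r$ maps to $A_r$ by an isogeny. This isogeny is an isomorphism by (c). By (d), the Albanese monodromy group surjects onto $\Gamma_r$.

By the Kaloujnine--Krasner embedding theorem, a finite solvable group whose successive composition factors have orders $p_1,\dots,p_r$ is a subgroup of $\Gamma_r$. When all $p_i$ equal $2$, the variety $A_r$ has $2r+1$ simple factors and $\Gamma_r$ is a Sylow $2$-subgroup of the symmetric group of degree $2^r$, which has derived length $r$.
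\end{proof}

\end{document}
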